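\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}^\infty_+(\T)}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Countable centralizers of smooth circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the countable groups which occur as the centralizer of a $C^\infty$ circle diffeomorphism with irrational rotation number. They are exactly the subgroups of $(\Q/\Z)\times\Q$ containing an element of infinite order. In particular $\Z^d$ never occurs for $d\geq2$. The main step is a recurrence property of commuting families: two commuting smooth diffeomorphisms whose rotation numbers are rationally independent from each other and from $1$ always generate a non-discrete group in the $C^\infty$ topology. Neither a small divisors condition nor closeness to rotations is assumed. The words which tend to the identity depend only on the rotation numbers.
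\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The symmetries of a circle diffeomorphism are closely tied to its small divisors. Let $f\in\Diff$, $\T=\R/\Z$, have an irrational rotation number $\alpha$, and let $Z(f)$ be its centralizer in $\Diff$. By Denjoy's theorem, the rotation number $\rho$ identifies $Z(f)$ with a subgroup of $\T$ containing $\alpha$. This subgroup is the whole circle when $f$ is smoothly conjugate to a rotation, which is always the case for Diophantine $\alpha$ by the theorems of Herman and Yoccoz \cite{He,Y1}. For Liouville numbers, Yoccoz \cite{Y2} showed that two opposite behaviours occur: the centralizer of a non-linearizable diffeomorphism may be uncountable, and it may be reduced to the iterates of $f$. Uncountable centralizers without linearization were also found by P\'erez-Marco \cite{PM} for holomorphic germs and by Eynard \cite{Ey} on the half-line.

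It is then natural to ask which countable groups are centralizers. The first case to decide is $\Z^2$: can $f$ have one independent symmetry $g$, and no symmetry other than the products $f^ag^b$? Following the local theorem of Moser \cite{Mo}, Fayad and Khanin \cite{FK} proved that a commuting pair is smoothly linearizable when its rotation numbers are \emph{collectively} Diophantine. The answer is therefore negative for such pairs. For the other rotation numbers there are non-linearizable pairs, and as far as we know the question has remained open. The results of Benhenda \cite{Be} on Liouville pairs, for instance, require one rotation number to lie in a residual set and deal with approximation by linearizable pairs.

Our use of commutation resembles the way Paul and Stolovitch \cite{PS} treat commuting quantum Hamiltonians on the torus. For each frequency they select the member of the family which has the best divisor, and the commutation relations then control all the other members at that frequency. They do so under a collective small divisors condition, inside a Newton scheme. We work where the collective condition fails, and by a method which is not perturbative.

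\medskip
The aim of this paper is to classify the countable centralizers. The central statement concerns pairs $(f,g)$ of the following kind.

\medskip
\centerline{\textbf{Main assumptions}}
\smallskip
\begin{itemize}
\item[(A1)] $f,g\in\Diff$ and $f\circ g=g\circ f$.
\item[(A2)] With $\alpha=\rho(f)$ and $\beta=\rho(g)$, the numbers $1,\alpha,\beta$ are linearly independent over $\Q$.
\end{itemize}
\medskip

The classification is the following.

\begin{theorem}\label{main}
Let $f\in\Diff$ have an irrational rotation number $\alpha$. Then either $\rho(Z(f))\subset(\Q+\Q\alpha)/\Z$, or $Z(f)$ has the cardinality of the continuum.

A countable group is isomorphic to $Z(f)$ for some such $f$ if and only if it is isomorphic to a subgroup of $(\Q/\Z)\times\Q$ containing an element of infinite order.
\end{theorem}

It results from two more precise statements. The first one gives the obstruction.

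\begin{theorem}\label{rec}
Let $1,\alpha,\beta$ be linearly independent over $\Q$. There is a sequence $(a_n,b_n)\in\Z^2\setminus\{0\}$, depending only on $\alpha$ and $\beta$, such that
\[
f^{a_n}\circ g^{b_n}\longrightarrow\id\quad\text{in the $C^\infty$ topology}
\]
for every pair $(f,g)$ satisfying {\rm(A1)} with rotation numbers $\alpha,\beta$. In particular the group generated by $f$ and $g$ is not discrete in $\Diff$.
\end{theorem}

The second one shows that there is no other obstruction.

\begin{theorem}\label{real}
Let $\Gamma$ be a group with $\Z^2\subset\Gamma\subset\Q^2$. There exist an irrational $\alpha$ and $f\in\Diff$ with rotation number $\alpha$ such that
\[
\rho(Z(f))=\{a+b\alpha:\ (a,b)\in\Gamma\}/\Z .
\]
Moreover every orientation preserving $C^2$ diffeomorphism commuting with $f$ belongs to $Z(f)$.
\end{theorem}

We single out the two ends of the list.

\begin{coro}[finitely generated centralizers]\label{fg}
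The finitely generated groups which occur as $Z(f)$, with $\rho(f)$ irrational, are exactly the groups $\Z\times\Z/m\Z$, $m\geq1$.
\end{coro}

\begin{coro}[divisible centralizers]\label{div}
There is $f$ with irrational rotation number such that $Z(f)\simeq(\Q/\Z)\times\Q$. Every countable centralizer of a diffeomorphism with irrational rotation number embeds in this one.
\end{coro}

We end this introduction with three comments.

First, Theorem \ref{rec} is a higher rank phenomenon. For a single diffeomorphism the analogous statement is false, by Yoccoz's example with trivial centralizer.

Second, apart from classical Denjoy theory, the only substantial result we use without proof is the theorem of \cite{FK}, recalled in Section \ref{proofrec}. Several ideas come from earlier work. The polynomial bound of Section \ref{growth} is in the line of Polterovich and Sodin \cite{PoS} and of Watanabe \cite{Wa}, who proved that $\liminf\|Df^n\|_0/n^2=0$; we need a bound at all times. Looking for a path in $\Z^d$ along which the images of an interval have small total length is an idea of Deroin, Kleptsyn and Navas \cite{DKN}. Controlling a displacement through a derivative of very high order goes back to \cite{Y1}. The mechanism behind Theorem \ref{real}, a succession of nearly parabolic maps, is that of \cite{Y2}; we arrange it so that the group can be prescribed.

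Finally, the proof of Theorem \ref{rec} loses derivatives, and we make no claim on analytic centralizers or on maps of finite smoothness. In Theorem \ref{real} the number $\alpha$ is produced by the construction.

\section*{Notations}

We write $R_\theta(x)=x+\theta$ and $T=R_1$. We work with lifts: $\D$ is the group of increasing $C^\infty$ diffeomorphisms of $\R$ commuting with $T$, and $\rho$ takes real values on $\D$. Composition is often written as a product, and $|I|$ is the length of an interval $I$. We set
\[
\|u\|_r=\max_{0\leq j\leq r}\ \sup_\R|D^ju|,\qquad \N(G)=\sup_\R|D\log DG| .
\]
If $G$ commutes with $T$, then $DG$ takes the value $1$, so that
\begin{equation}\label{DG}
|\log DG|\leq\N(G).
\end{equation}
The letter $C$ denotes positive constants which may change from line to line.

\section{Strategy of the proofs}\label{strategy}

The following perturbative computation is only a guide. If $\gamma=R_\theta+u$ and $\eta=R_\omega+v$ commute, then
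\begin{equation}\label{compat}
(e^{2\pi ik\omega}-1)\,\widehat u(k)=(e^{2\pi ik\theta}-1)\,\widehat v(k)+\text{quadratic terms}.
\end{equation}
This is the analogue of the almost compatibility relation of \cite[Sections 2 and 3]{PS}. Suppose that $\alpha$ and $\beta$ are both extremely close to rationals with a common denominator $q$, and let $\gamma$ be a word in $f,g$ whose rotation number $\theta$ is extremely small. For each $0<|k|<q$ some member $\eta$ of the group has a good divisor at $k$. Selecting it in \eqref{compat} shows that $\widehat u(k)$ is negligible. Thus $u$ should be flat down to the scale $1/q$.

Far from rotations we replace \eqref{compat} by the exact identity
\begin{equation}\label{transport}
u(\eta(x))=\eta(\gamma(x))-\eta(x),\qquad u=\gamma-\id,
\end{equation}
and we select $\eta$ according to the point to be reached rather than the frequency. The proof of Theorem \ref{rec} then has three steps.
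\begin{itemize}
\item Derivatives of words grow at most polynomially with their length. By \eqref{transport}, $u$ is then extremely small on a set which is $2/q$-dense for the invariant measure.
\item With two generators, $\gamma$ can be chosen of length at most $2\sqrt q$. Hence some interval $J$ of measure of order $1/q$ has images, along the word $\gamma$, of total length $O(q^{-1/2})$. On $J$, rescaled to unit size, the derivative of $u$ of order $k+1$ gains a factor $q^{-k/2}$.
\item Lagrange interpolation makes $u$ small on the whole of $J$. The identity \eqref{transport} carries this to the circle, and convexity inequalities give the $C^r$ estimates.
\end{itemize}

\begin{remark}[Relevance of (A2)]
With one generator the natural word is $f^q$. The images of $J$ then have a total length of order $1$, and the second step gives nothing. With two generators short resonant words always exist, and (A2) guarantees that they are not the identity.
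\end{remark}

For Theorem \ref{real} we build the action of $\Gamma$ through infinitely many changes of scale. At each scale one element of $\Gamma$ is the unit translation and another one is nearly parabolic. A commuting map must preserve the place where the latter almost has a fixed point, and this forces it to be almost a translation at the next scale.

\section{Classical tools and first estimates}\label{tools}

\subsection{Denjoy theory}
We refer to \cite{He} for the facts recalled here. The rotation number is additive on commuting elements, and for each $\eta\in\D$ there is $x$ with $\eta(x)=x+\rho(\eta)$.

Let $f\in\D$ with $\alpha=\rho(f)$ irrational. There is an increasing homeomorphism $h$ of $\R$, commuting with $T$, such that $hf=R_\alpha h$. Every increasing homeomorphism $\eta$ commuting with $f$ and $T$ satisfies
\begin{equation}\label{conj}
h\,\eta=R_{\rho(\eta)}\,h .
\end{equation}
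So these homeomorphisms form an abelian group on which $\rho$ is injective. Their projections to $\T$ are all the orientation preserving homeomorphisms commuting with the projection of $f$. We write $\mu(I)=|h(I)|$.

Let $p_k/q_k$ be the convergents of $\alpha$, with $q_0=1$. Let $a_k$ be its partial quotients and $\theta_k=|q_k\alpha-p_k|$. Then
\[
q_{k+1}=a_{k+1}q_k+q_{k-1},\qquad\theta_{k-1}=a_{k+1}\theta_k+\theta_{k+1},
\]
and $j\alpha$ is at distance at least $\theta_{k-1}$ from $\Z$ for $0<j<q_k$. Cutting an interval into $j$ pieces whose images are disjoint modulo $1$, we get for $k\geq1$
\begin{equation}\label{disj}
\mu(I)\leq j\,\theta_{k-1}\quad\Longrightarrow\quad\sum_{i<q_k}|f^i(I)|\leq j .
\end{equation}
Denjoy's inequality states that
\begin{equation}\label{denjoy}
|\log Df^{q_k}|\leq\N(f)\qquad(k\geq0).
\end{equation}

\subsection{Derivatives along a word}
Let $\mathcal S\subset\D$ be finite. For a word $\eta=s_n\cdots s_1$ with letters in $\mathcal S$, let $\eta_0=\id$ and $\eta_i=s_i\cdots s_1$. From
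\begin{equation}\label{cocycle}
\log D\eta=\sum_{i<n}(\log Ds_{i+1})\circ\eta_i
\end{equation}
we get the usual distortion estimate: for $x,y$ in an interval $I$ and $j\leq n$,
\begin{equation}\label{dist}
|\log D\eta_j(x)-\log D\eta_j(y)|\leq\max_{s\in\mathcal S}\N(s)\ \sum_{i<n}|\eta_i(I)| .
\end{equation}

\begin{lemma}\label{word}
Let $\Sigma=\sum_{i<n}D\eta_i$. For each $r\geq0$ there is $C$, depending only on $r$ and $\mathcal S$, such that pointwise
\[
|D^{r+1}\eta|\leq C\,D\eta\ \Sigma^r .
\]
\end{lemma}

\begin{proof}
The case $r=0$ is trivial. Assume the estimate up to $r-1$, for all words. Let $1\leq j\leq r$, $i<n$ and $\varphi=\log Ds_{i+1}$. The derivative $D^j(\varphi\circ\eta_i)$ is a sum of terms
\[
(D^k\varphi)\circ\eta_i\cdot D^{j_1}\eta_i\cdots D^{j_k}\eta_i,\qquad k\geq1,\quad j_l\geq1,\quad j_1+\dots+j_k=j .
\]
The sum attached to $\eta_i$ is at most $\Sigma$, and $D\eta_i\leq\Sigma$. So each term is bounded by $C(D\eta_i)^k\Sigma^{j-k}\leq C\,D\eta_i\,\Sigma^{j-1}$. Summing over $i$ in \eqref{cocycle} gives $|D^j\log D\eta|\leq C\Sigma^j$. Finally $D^{r+1}\eta/D\eta$ is a sum of products of such derivatives whose orders add up to $r$.
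\end{proof}

\section{Fundamental estimates: growth of the iterates}\label{growth}

\begin{proposition}\label{poly}
Let $f\in\D$ have an irrational rotation number. There is $C$ such that
\[
\|\log Df^n\|_0\leq C\log(1+|n|)\qquad\text{for all }n\in\Z .
\]
\end{proposition}

The constants of this section depend only on $f$. We first treat the multiples of one denominator.

\begin{lemma}\label{block}
For $k\geq0$ and $1\leq b\leq a_{k+1}$, one has $\|\log Df^{bq_k}\|_0\leq C\log(1+b)$.
\end{lemma}

\begin{proof}
The case $k=0$ concerns finitely many iterates, so let $k\geq1$. Put $\varphi=f^{q_k}T^{-p_k}$ and $u=|\varphi-\id|$, a smooth positive function. Fix $x\in\R$ and let
\[
I_j=h^{-1}\big([h(x)-j\theta_{k-1},\,h(x)+j\theta_{k-1}]\big)\quad(j=1,2),\qquad\ell=|I_2| .
\]
The interval $I_2$ consists of four consecutive fundamental domains of $f^{q_{k-1}}T^{-p_{k-1}}$. Their lengths are comparable by \eqref{denjoy}. So both components of $I_2\setminus I_1$ have length at least $c\ell$, with $c>0$ depending only on $f$.

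By \eqref{disj} and \eqref{dist}, we have $Df^i\leq C|f^i(I_2)|/\ell$ on $I_2$ for $i<q_k$. Hence, on $I_2$,
\[
|D\log D\varphi|\leq\N(f)\sum_{i<q_k}Df^i\leq C/\ell ,
\]
and \eqref{denjoy} gives $|D^2u|\leq C/\ell$.

Let $y\in I_1$. Since $\theta_k<\theta_{k-1}$, we have $\varphi(y)\in I_2$, so $u(y)\leq\ell$. With $s=c\sqrt{\ell u(y)}$, both points $y\pm s$ lie in $I_2$, and
\[
0<u(y\pm s)\leq u(y)\pm s\,Du(y)+Cs^2/\ell .
\]
Therefore $|Du(y)|\leq C\sqrt{u(y)/\ell}$. In other words the function $v=\sqrt{u/\ell}$ satisfies $v\leq1$ and $|Dv|\leq C/\ell$ on $I_1$.

The points $x_j=\varphi^j(x)$, $0\leq j\leq b$, lie in $I_1$ because $b\theta_k\leq\theta_{k-1}$. Let $v_j=v(x_j)$. As $|x_{j+1}-x_j|=\ell v_j^2$, we get $|v_{j+1}-v_j|\leq Cv_j^2$ for $j<b$. Moreover $v_j\leq Cv_{j+1}$ by \eqref{denjoy}. Thus $|v_{j+1}^{-1}-v_j^{-1}|\leq C$, and $|v_b^{-1}-v_0^{-1}|\leq Cb$. Multiplying by $v_0\leq1$, or by $v_b\leq1$, we obtain
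\[
|\log(v_b/v_0)|\leq\log(1+Cb).
\]
Let now $I$ be the interval with endpoints $x$ and $\varphi(x)$. We have $\mu(I)=\theta_k$ and $bq_k\leq q_{k+1}$. By \eqref{disj} and \eqref{dist}, $\log Df^{bq_k}(x)$ differs by at most $\N(f)$ from
\[
\log\frac{|\varphi^b(I)|}{|I|}=2\log\frac{v_b}{v_0}.
\]
As $b\geq1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poly}]
We may assume $n>0$. Let $q_m\leq n<q_{m+1}$. Successive Euclidean divisions give $n=\sum_{k\leq m}b_kq_k$ with $0\leq b_k\leq a_{k+1}$. We have $1+b_k\leq2q_{k+1}/q_k$ for $k<m$, and $1+b_m\leq2n/q_m$. Since $q_m\geq2^{(m-1)/2}$,
\[
\prod_{k\leq m}(1+b_k)\leq2^{m+1}n\leq4n^3 .
\]
We conclude by the chain rule and Lemma \ref{block}.
\end{proof}

\section{Fundamental estimates: a collective resonance}\label{resonance}

In this section $f,g\in\D$ commute and have irrational rotation numbers $\alpha,\beta$. The \emph{length} of the word $f^ag^bT^c$ is $|a|+|b|$. By Proposition \ref{poly} there is an integer $A\geq1$ such that, for every $q\geq2$,
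\begin{equation}\label{A}
D\eta\leq q^A\qquad\text{for all words $\eta$ of length at most }2q .
\end{equation}

\begin{proposition}\label{key}
For every $r\geq1$ there are $K$, $Q$ and $C$ with the following property. Let $q\geq Q$, $p$, $p'$ be integers with $\gcd(p,p',q)=1$ and
\[
\delta:=\max(|q\alpha-p|,|q\beta-p'|)\leq q^{-K}.
\]
Let $a,b,c$ be integers with
\begin{equation}\label{short}
0<\max(|a|,|b|)\leq\sqrt q,\qquad ap+bp'+cq=0 .
\end{equation}
Then $\gamma=f^ag^bT^c$ satisfies $\|\gamma-\id\|_r\leq C/q$.
\end{proposition}

We set
\begin{equation}\label{kK}
k=4\big(A+r(A+1)+1\big),\qquad K=(A+2)k,\qquad Q=(8k+4)^2 .
\end{equation}
The constants $C$ depend only on $f,g,r$. Let $u=\gamma-\id$. By \eqref{short}, $|\rho(\gamma)|\leq2\delta$. Note also that $\delta\leq1/(4q)$.

\subsection{Selecting a member of the family}

\begin{lemma}\label{net}
Let $I$ be a compact interval with $\mu(I)\geq2/q$. Then:
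\begin{enumerate}
\item $|I|\geq q^{-A-1}$;
\item $I$ contains a point $y$ with $|u(y)|\leq2\delta q^A$;
\item $\|u\|_0\leq q^A\sup_I|u|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\gcd(p,p',q)=1$, every $j\in\{0,\dots,q-1\}$ can be written $j=a'p+b'p'+c'q$ with $0\leq a',b'<q$. Let $\eta_j=f^{a'}g^{b'}T^{c'}$, and extend the definition to $j\in\Z$ by $\eta_{j+q}=T\eta_j$. These words have length at most $2q$ and
\[
|\rho(\eta_j)-j/q|\leq2\delta\leq1/(2q).
\]
So every closed interval of length $2/q$ contains some $\rho(\eta_j)$. By \eqref{conj}, the intervals $\eta_j(I)$ cover $\R$, and for every $x\in\R$ one of the points $\eta_j(x)$ belongs to $I$.

The intervals $\eta_j(I)$, $0\leq j<q$, cover the circle, so \eqref{A} gives (1). By \eqref{transport} and \eqref{A},
\[
|u(\eta_j(x))|\leq q^A|u(x)|\qquad(x\in\R,\ j\in\Z).
\]
This gives (3). It also gives (2), by starting from a point $x$ where $u(x)=\rho(\gamma)$.
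\end{proof}

\subsection{An interval with small images}

\begin{lemma}\label{good}
There is a compact interval $J$ with $\mu(J)=(4k+2)/q$ and $|J|\leq1$ such that
\[
|J|^{k+1}\sup_J|D^{k+1}u|\leq Cq^{A-k/2}.
\]
\end{lemma}

\begin{proof}
Write $f^ag^b$ as a word in the letters $f^{\pm1},g^{\pm1}$, of length $n$ with $1\leq n\leq2\sqrt q$. Let $\gamma_0=\id,\gamma_1,\dots,\gamma_n$ be its partial products. Put $w=(4k+2)/q$ and $J_y=h^{-1}([y,y+w])$. By \eqref{conj},
\[
|\gamma_i(J_y)|=h^{-1}(y+\rho(\gamma_i)+w)-h^{-1}(y+\rho(\gamma_i)).
\]
Since $h^{-1}-\id$ is $1$-periodic, the integral of this quantity over $y\in[0,1]$ equals $w$. Hence for some $y$ the interval $J=J_y$ satisfies
\[
\sigma:=\sum_{i<n}|\gamma_i(J)|\leq nw\leq(8k+4)q^{-1/2}\leq1 .
\]
In particular $|J|\leq1$. By \eqref{dist} we have $D\gamma_i\leq C|\gamma_i(J)|/|J|$ on $J$, so that $\sum_{i<n}D\gamma_i\leq C\sigma/|J|$ there. Lemma \ref{word} and \eqref{A} give
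\[
|D^{k+1}u|=|D^{k+1}\gamma|\leq Cq^A(\sigma/|J|)^k\qquad\text{on }J. \qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Cut $J$ into $2k+1$ consecutive intervals of $\mu$-measure $2/q$. In the first one, the third one, and so on, choose a point given by Lemma \ref{net}(2). We obtain $k+1$ points of $J$ at which $|u|\leq2\delta q^A$. By Lemma \ref{net}(1), applied to the intervals in between, their mutual distances are at least $q^{-A-1}$.

Let $\Pi$ be the polynomial of degree at most $k$ which interpolates $u$ at these points. Since $|J|\leq1$, Lagrange's formula and \eqref{kK} give
\[
\sup_J|\Pi|\leq2(k+1)\,\delta\,q^{A+(A+1)k}\leq Cq^{A-k}.
\]
The interpolation error is bounded by Lemma \ref{good}:
\[
\sup_J|u-\Pi|\leq|J|^{k+1}\sup_J|D^{k+1}u|\leq Cq^{A-k/2}.
\]
Lemma \ref{net}(3) now yields
\begin{equation}\label{C0}
\|u\|_0\leq Cq^{2A-k/2}.
\end{equation}
On the other hand $\sum_{i<n}D\gamma_i\leq2q^{A+1}$ on $\R$ by \eqref{A}. Together with Lemma \ref{word} and \eqref{C0}, this gives $\|u\|_{2r}\leq Cq^{2r(A+1)}$. By Hadamard's convexity inequality,
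\[
\|u\|_r\leq C\|u\|_0^{1/2}\|u\|_{2r}^{1/2}\leq Cq^{A+r(A+1)-k/4}=C/q .
\]
The proposition is proved. \qed

\section{Proof of the recurrence theorem}\label{proofrec}

We prove Theorem \ref{rec}, choosing real representatives $\alpha,\beta$ and the corresponding lifts $f,g\in\D$.

\subsection{The collectively Diophantine case}
Suppose that there are $\nu,c>0$ such that
\begin{equation}\label{DC}
\max\big(\mathrm{dist}(q\alpha,\Z),\mathrm{dist}(q\beta,\Z)\big)\geq c\,q^{-\nu}\qquad\text{for all }q\geq1 .
\end{equation}
Theorem 1 of \cite{FK} states that, under \eqref{DC}, commuting elements of $\Diff$ with rotation numbers $\alpha,\beta$ are conjugate to $R_\alpha,R_\beta$ by one and the same element of $\Diff$. Any sequence $(a_n,b_n)\neq0$ with $a_n\alpha+b_n\beta\to0$ in $\T$ then has the required property.

\subsection{The collectively Liouville case}
If \eqref{DC} fails for all $\nu,c$, then for each $n\geq1$ there are integers $q\geq1$, $p$, $p'$ with
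\[
\max(|q\alpha-p|,|q\beta-p'|)\leq q^{-n}/n .
\]
Dividing the three integers by their greatest common divisor preserves this inequality, so we may assume $\gcd(p,p',q)=1$. As $\alpha$ is irrational, $q\to\infty$ when $n\to\infty$.

There are more than $q$ integer points in $[0,\sqrt q]^2$. Two of them give the same value to $ap+bp'$ modulo $q$, and their difference provides a solution $(a_n,b_n,c_n)$ of \eqref{short}. This choice involves only $\alpha$ and $\beta$. For fixed $f,g$ and $r$, Proposition \ref{key} applies as soon as $n$ is large. Hence $f^{a_n}g^{b_n}T^{c_n}\to\id$ in $C^r$, for every $r$.

In both cases (A2) shows that $f^{a_n}g^{b_n}$ is not the identity of the circle. \qed

\section{Construction of prescribed centralizers}\label{construction}

This section contains the proof of Theorem \ref{real}. It does not use Sections \ref{growth}--\ref{proofrec}.

\subsection{One change of scale}\label{onestep}
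Fix a smooth $1$-periodic function $V:\R\to[0,1]$, positive outside $\Z$, such that $V(x)=x^2$ for $|x|\leq1/8$ and $V=1$ on $[1/4,3/4]$. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Let $\kappa_*\leq1/16$ and $\delta_*\leq1/4$ be positive numbers with
\[
\kappa_*\|DV\|_0\leq\log2,\qquad\delta_*(1+\|D\chi\|_0)\leq1/2 .
\]
For $0<\kappa\leq\kappa_*$ and $0<\ep\leq1/2$ set
\[
X=\kappa\big(\ep+(1-\ep)V\big),\qquad t(x)=\int_{1/2}^x\frac{dy}{X(y)},\qquad P=\int_0^1\frac{dy}{X(y)} .
\]
For fixed $\kappa$, the number $P$ is a continuous decreasing function of $\ep$ which tends to $\infty$ as $\ep\to0$. We have $t\circ T=t+P$, and $t(x)=(x-\frac12)/\kappa$ on $[1/4,3/4]$. In particular $[t(0),t(1)]\subset[4-P,P-4]$. The flow $\Phi_s$ of $X$ satisfies $X\circ\Phi_s=D\Phi_s\cdot X$, and $1/2\leq D\Phi_s\leq2$ for $0\leq s\leq1$.

Let $M\in\D$ commute with $R_P$ and satisfy $\|M-\id\|_2\leq\delta_*$. Define
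\[
\psi=\id+\chi\cdot(M-\id),\qquad\xi=\psi^{-1}T\psi,\qquad F=R_PM .
\]
Then $1/2\leq D\psi\leq2$, and $\xi=T$ outside $[-1,1]$. For $s\in[1-P,0]$ we have
\[
\psi(s+P)=M(s)+P=F(\psi(s)).
\]
As $F$ has no fixed point, the restriction of $\psi$ to $[1-P,P]$ extends to a smooth diffeomorphism $\Psi$ of $\R$ with $\Psi R_P=F\Psi$. We put
\[
H=\Psi\circ t,\qquad S=S(\kappa,\ep,M)=H^{-1}TH .
\]
Since $F$ commutes with $T$, we have $S\in\D$, and
\begin{equation}\label{renorm}
HSH^{-1}=T,\qquad HTH^{-1}=R_PM .
\end{equation}
The following formulas are read off from the definitions:
\begin{gather}
H=t\ \text{ on }[-\tfrac14,\tfrac12],\qquad H(x)=\psi\big((x-\tfrac12)/\kappa\big)\ \text{ on }[\tfrac14,\tfrac34],\label{H}\\
S(x)=\Phi_1(x)+\kappa\,(\xi-T)\big((x-\tfrac12)/\kappa\big)\quad\text{on }[0,1].\label{S}
\end{gather}
The last term in \eqref{S} is supported in $|x-\frac12|\leq\kappa$ and does not depend on $\ep$. Using $1/2\leq\xi-\id\leq2$ on this interval, and the bounds on $D\Phi_s$ elsewhere, we get
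\begin{equation}\label{disp}
X/2\leq S-\id\leq2X .
\end{equation}

\begin{lemma}\label{neck}
Let $G$ be an increasing $C^2$ diffeomorphism of $\R$ which commutes with $T$ and $S$, with $|G(0)|\leq1/2$ and $\N(G)\leq K$. Let $\widehat G=HGH^{-1}$.
\begin{enumerate}
\item $\N(\widehat G)\leq B(K,\kappa,\ep)$, where the bound does not depend on $G$ or $M$.
\item For every $\nu>0$ there is $\ep(K,\nu)>0$, independent of $G,M,\kappa$, such that $|G(0)|\leq\nu$ and $\N(\widehat G)\leq\nu$ whenever $\ep\leq\ep(K,\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=[0,S(0)]$. The map $\widehat G$ commutes with $T$, and $H(I)$ has length $1$. It is therefore enough to bound $D\log D\widehat G$ on $H(I)$.

Both $I$ and $G(I)$ lie in $[-1,2]$. On $[i,i+1]$ we have $H=F^i\circ\psi\circ t\circ T^{-i}$. So $\log DH$ and its derivative are bounded on $[-1,2]$ in terms of $\kappa$ and $\ep$ only. With \eqref{DG}, this proves (1).

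In the rest of the proof $C$ depends only on $K$. We have $SG-G=GS-G\leq e^K(S-\id)$, so \eqref{disp} gives $X\circ G\leq4e^KX$. As $S(0)=\Phi_1(0)$, we have $X\leq2\kappa\ep$ on $I$. It follows that $V\leq16e^K\ep$ on $I\cup G(I)$. For small $\ep$, the set where this inequality holds is the union of the intervals $|x-j|\leq4e^{K/2}\sqrt\ep$, $j\in\Z$. Since $|G(0)|\leq1/2$, the intervals $I$ and $G(I)$ both lie in the one with $j=0$. In particular $|G(0)|\leq C\sqrt\ep$.

On this interval $|DX|\leq C\sqrt\ep$, and $DH=1/X$ by \eqref{H}. For $x\in I$, using $X\geq\kappa\ep$, we find
\[
D\widehat G(H(x))=\frac{X(x)\,DG(x)}{X(G(x))}\leq2e^K .
\]
Taking the logarithmic derivative gives
\[
(D\log D\widehat G)(H(x))=X(x)\,D\log DG(x)+DX(x)-DX(G(x))\,D\widehat G(H(x)).
\]
Each term is bounded by $C\sqrt\ep$, which proves (2).
\end{proof}

\subsection{Choice of the parameters}
Write $\Gamma$ as the union of finitely generated groups $\Z^2=\Gamma_0\subset\Gamma_1\subset\cdots$, not necessarily distinct. Each $\Gamma_n$ is free abelian of rank $2$. Let $d_n=[\Gamma_{n+1}:\Gamma_0]$.

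We first choose numbers $e_n\in(0,1/2]$ and $\kappa_n\in(0,\kappa_*]$, starting from $e_0=1/2$. Given $e_n$, take $\kappa_n$ so small that $\kappa_nd_n\leq2^{-n}$ and that $\|\Phi_1-\id\|_{n+2}\leq e_n/2$ for $\kappa=\kappa_n$ and all $\ep$. This is possible because $X/\kappa$ is bounded in every $C^r$ norm, uniformly in $\ep$. Then take $e_{n+1}$ so small that the following holds. If $S'\in\D$ satisfies $\|S'-\id\|_{n+3}\leq e_{n+1}$, and $1\leq l,m\leq d_n$, then the map
\[
M(s)=\tfrac1m\,(S')^{l}(ms)
\]
satisfies $\|M-\id\|_2\leq\delta_*$, and the last term in \eqref{S}, for $\kappa=\kappa_n$, has $C^{n+2}$ norm at most $e_n/2$. We also set
\begin{equation}\label{nu}
\nu_n=\tfrac1{16}\min\big(\kappa_n/d_n,\ \kappa_{n+1}/d_{n+1}\big).
\end{equation}

Next we choose inductively bases $(\tau_n,\gamma_n)$ of $\Gamma_n$ and numbers $\ep_n$, starting from $\tau_0=(1,0)$ and $\gamma_0=(0,1)$. Suppose that $(\tau_n,\gamma_n)$ and $\ep_0,\dots,\ep_{n-1}$ are known. With $B_i=B(\,\cdot\,,\kappa_i,\ep_i)$ from Lemma \ref{neck}, let
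\[
K_n=\max\big(1,\ B_{n-1}\circ\dots\circ B_0(n)\big).
\]
There is a basis $(\tau_{n+1},\gamma_{n+1})$ of $\Gamma_{n+1}$ such that
\begin{equation}\label{bases}
\gamma_n=m_n\tau_{n+1},\qquad\tau_n=b_n\tau_{n+1}+l_n\gamma_{n+1},
\end{equation}
with integers $m_n,l_n\geq1$ and $b_n$. Here $m_nl_n=[\Gamma_{n+1}:\Gamma_n]\leq d_n$. Subtracting a multiple of $\tau_{n+1}$ from $\gamma_{n+1}$ makes $b_n$ as large as we wish. We take it so large that the equation $P=b_n/m_n$, with $\kappa=\kappa_n$, has a solution
\[
\ep_n\leq\min\big(1/2,\ \ep(K_n,\nu_n)\big).
\]

\subsection{Convergence of the construction}

\begin{lemma}\label{chain}
There is a sequence $S_n\in\D$ with $\|S_n-\id\|_{n+2}\leq e_n$ and
\begin{equation}\label{rel}
S_n=S(\kappa_n,\ep_n,M_n),\qquad M_n(s)=\tfrac1{m_n}\,S_{n+1}^{\,l_n}(m_ns).
\end{equation}
\end{lemma}

\begin{proof}
A map $M_n$ of this form commutes with $R_{1/m_n}$, hence with $T$ and with $R_{b_n/m_n}$. Given $k$, set $S^{(k)}_k=\id$ and define $S_n^{(k)}$ for $n<k$ by \eqref{rel}, going downwards. By the choice of $e_n$ and $\kappa_n$, each step is well defined and $\|S_n^{(k)}-\id\|_{n+2}\leq e_n$.

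By \eqref{S}, the map $S_{n+1}\mapsto S_n$ is continuous in the $C^\infty$ topology and sends $C^r$-bounded sets to $C^r$-bounded sets. For $j\geq n$, the sequence $(S_j^{(k)})_{k\geq j}$ is bounded in $C^{j+2}$, and therefore so is $(S_n^{(k)})_{k\geq j}$. A diagonal subsequence thus converges in $C^\infty$ for every $n$. The limits belong to $\D$ since $e_n\leq1/2$, and they satisfy \eqref{rel}.
\end{proof}

Let $\A_n$ be the action of $\Gamma_n$ on $\R$ defined by $\A_n(\tau_n)=T$ and $\A_n(\gamma_n)=S_n$. Let $H_n$ be the map $H$ attached to $(\kappa_n,\ep_n,M_n)$, and let $L_n(x)=m_nH_n(x)$. By \eqref{renorm} and \eqref{rel},
\[
L_nS_nL_n^{-1}=T^{m_n},\qquad L_nTL_n^{-1}=T^{b_n}S_{n+1}^{\,l_n}.
\]
In view of \eqref{bases}, $L_n$ conjugates $\A_n$ to the restriction of $\A_{n+1}$ to $\Gamma_n$. With $W_0=\id$ and $W_n=L_{n-1}\cdots L_0$, the actions $W_n^{-1}\A_nW_n$ therefore extend one another. They define an action $\A$ of $\Gamma$ by elements of $\D$, with $\A(\tau_0)=T$. We set
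\[
f=\A(\gamma_0),\qquad\alpha=\rho(f),\qquad\lambda_n=\rho(\A(\tau_n))>0 .
\]
As $\rho\circ\A$ is a homomorphism, $\rho(\A(a,b))=a+b\alpha$ for $(a,b)\in\Gamma$.

If an increasing homeomorphism $G$ commutes with $\A(\Gamma)$, we write $G_n=W_nGW_n^{-1}$. This map commutes with $T$ and $S_n$, and
\begin{equation}\label{scale}
\rho(G)=\lambda_n\,\rho(G_n).
\end{equation}
Indeed, let $\tau=\A(\tau_n)$, $k\geq1$, and let $p$ satisfy $\tau^p(0)\leq G^k(0)\leq\tau^{p+1}(0)$. Then $k\rho(G)$ and $k\lambda_n\rho(G_n)$ both lie in $[p\lambda_n,(p+1)\lambda_n]$, and we let $k\to\infty$.

By \eqref{disp} and \eqref{scale}, $0<\rho(\A(\gamma_n))\leq2\kappa_n\lambda_n$. With \eqref{bases} this gives $\lambda_{n+1}\leq\lambda_n/8$, so $\lambda_n\leq1$ and $\lambda_n\to0$. Moreover $d_n\gamma_n\in\Z^2$, and the rotation number of $\A(d_n\gamma_n)$ lies in $(0,2^{1-n}]$. Hence $\Z+\Z\alpha$ is not discrete, and $\alpha$ is irrational.

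\subsection{The centralizer}
Let $G$ be an increasing $C^2$ diffeomorphism commuting with $T$ and $f$. By \eqref{conj} it commutes with $\A(\Gamma)$. We must show that $G\in\A(\Gamma)$, and for this we are free to multiply $G$ by elements of $\A(\Gamma)$. Multiplying by a power of $\A(\tau_i)$ changes $G_i$ by an integer translation. So it can be used to ensure $|G_i(0)|\leq1/2$ without changing $\N(G_i)$. Note also that
\[
\N(G_{i+1})=\tfrac1{m_i}\N(H_iG_iH_i^{-1})\leq\N(H_iG_iH_i^{-1}).
\]

Choose an integer $n_0\geq\N(G)$, and perform this normalization successively for $i=0,1,\dots,n_0+1$. Lemma \ref{neck}(1), used for $i<n_0$, gives $\N(G_{n_0})\leq K_{n_0}$. Lemma \ref{neck}(2), used for $i=n_0$, gives $\N(G_{n_0+1})\leq\nu_{n_0}$. After the last normalization we therefore have, for $n=n_0+1$,
\begin{equation}\label{ind}
\N(G_n)\leq\nu_{n-1},\qquad|G_n(0)|\leq1/2 .
\end{equation}
From now on $G$ is fixed. We show that \eqref{ind} holds for all $n>n_0$.

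Assume it for $n$. Since $\nu_{n-1}\leq1\leq K_n$, Lemma \ref{neck}(2) gives $\N(G_{n+1})\leq\nu_n$ and $|G_n(0)|\leq\nu_n$. By \eqref{DG} we have $|DG_n-1|\leq2\nu_{n-1}$, so that by \eqref{nu}
\[
|G_n(\tfrac12)-\tfrac12|\leq\nu_n+\nu_{n-1}\leq\frac{\kappa_n}{8d_n}.
\]
By \eqref{H}, $H_n(\frac12)=0$ and $DH_n\leq2/\kappa_n$ on $[1/4,3/4]$. Hence
\[
|G_{n+1}(0)|=m_n\,|H_n(G_n(\tfrac12))|\leq1/4 ,
\]
which completes the induction.

It follows from \eqref{ind} that $|\rho(G_n)|\leq1$. By \eqref{scale}, $|\rho(G)|\leq\lambda_n$ for all large $n$. Thus $\rho(G)=0$, and $G=\id$ by \eqref{conj}. Theorem \ref{real} is proved. \qed

\section{The classification}\label{classification}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that some $g\in Z(f)$ has a rotation number outside $(\Q+\Q\alpha)/\Z$. Then $(f,g)$ satisfies (A1) and (A2), and $Z(f)$ is not discrete by Theorem \ref{rec}. It is a closed subgroup of the Polish group $\Diff$, hence a Polish space without isolated points. So it has the cardinality of the continuum.

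Consequently, if $Z(f)$ is countable, $\rho$ embeds it in $(\Q+\Q\alpha)/\Z\simeq(\Q/\Z)\times\Q$. It contains $f$, which has infinite order.

Conversely, let $\Lambda\subset(\Q/\Z)\times\Q$ contain an element of infinite order. A multiple of this element has the form $(0,b)$ with $b\neq0$. After dividing the second coordinate by $b$, we may assume $(0,1)\in\Lambda$. The preimage $\Gamma$ of $\Lambda$ in $\Q^2$ then contains $\Z^2$. Theorem \ref{real} provides $f$ with $Z(f)\simeq\Gamma/\Z(1,0)=\Lambda$.
\end{proof}

Corollary \ref{div} is immediate. For Corollary \ref{fg}, a finitely generated subgroup of $(\Q/\Z)\times\Q$ has rank at most one. Its torsion subgroup is a finite subgroup of $\Q/\Z$, hence cyclic. Conversely every $\Z\times\Z/m\Z$ embeds in $(\Q/\Z)\times\Q$.

\end{document}
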